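\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm,paralist}
\title{On the size of singularities in Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\m}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\dt}{\,\frac{d\tau}{\tau}}

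\begin{document}
\maketitle
\parskip=6pt

\begin{abstract}
We prove that the singular set of a closed Ricci flow with singular time $T$
has volume at most $C(T-t)$ at time $t$. The rate is optimal, the dimension is
arbitrary and no Type I bound is assumed. For closed manifolds this strengthens
the volume theorem of Enders, M\"uller and Topping \cite{EMT}. It follows from
a uniform $L^1$ bound on the curvature, previously known in dimensions up to
four and for Type I flows.

We also show that the optimal rate occurs only in the presence of a
cylindrical blow-up, and that the scalar curvature reaches the Type I rate at
almost every singular point.
\end{abstract}

\section{Introduction}\label{intro}

Let $(\m^n,g(t))$, $t\in[0,T)$, $T<\infty$, be a solution of the Ricci flow
\[
\frac{\partial}{\partial t}g=-2\Ric_{g(t)}
\]
on a closed connected manifold of dimension $n\ge3$. We call this a
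\textbf{closed Ricci flow}. It is of \textbf{Type I} if $(T-t)|\Rm|$ is bounded.

\begin{defn}
The \textbf{singular set} $\Sigma\subseteq\m$ is the complement of the union of
all open sets $U$ for which $|\Rm|$ is bounded on $U\times[0,T)$.
\end{defn}

Enders, M\"uller and Topping \cite[Theorems 1.4, 1.8, 1.9]{EMT} proved three
results about Type I flows. Blow-ups at points of $\Sigma$ subconverge to
nonflat shrinking solitons, the scalar curvature $R$ blows up at the Type I rate
at each point of $\Sigma$, and $\Vol_{g(t)}(\Sigma)\to0$ if this volume is
initially finite. Our first result removes the Type I hypothesis from the last
statement and gives the optimal rate.

\begin{thm}\label{main1}
For every closed Ricci flow on $[0,T)$ there is $C<\infty$ such that
\[
\Vol_{g(t)}(\Sigma)\le C\,(T-t)\qquad\text{for all }t\in[0,T).
\]
\end{thm}

We obtain this from an integral bound on the following quantity.

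\begin{defn}
For a flow on a time interval $I$, the \textbf{curvature radius} $r_{\Rm}(x,t)$
is the supremum of all $r>0$ such that $|\Rm|\le r^{-2}$ on
$B_{g(t)}(x,r)\times([t-r^2,t+r^2]\cap I)$.
\end{defn}

\begin{thm}\label{main2}
For every closed Ricci flow on $[0,T)$ there is $C<\infty$ such that
\[
\int_\m|\Rm|\,dvol_{g(t)}\le\int_\m r_{\Rm}^{-2}\,dvol_{g(t)}\le C
\qquad\text{for all }t\in[0,T).
\]
In particular, $t\mapsto\Vol_{g(t)}(\m)$ is Lipschitz on $[0,T)$.
\end{thm}

\begin{rmk}
Both theorems are sharp. On the product of a shrinking $S^2$ with a flat torus,
$\Sigma=\m$ has volume $c(T-t)$, and $\int|\Rm|^p$ is unbounded for every $p>1$.
\end{rmk}

For Type I flows, Gianniotis \cite{G1,G2} obtained estimates of this kind with
an arbitrarily small loss in the exponent. The loss was removed by Gianniotis
\cite{G4} for $n=3$ and by Gianniotis--Leskas \cite{GL} for all $n$. Without the
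Type I bound, Fang--Li \cite[Theorem 1.14]{FL1}, building on Bamler \cite{B2},
bounded $\int r_{\Rm}^{-2+\ep}$ in all dimensions. They proved Theorem
\ref{main2} for $n\le4$ in \cite{FL2}, using a neck decomposition and a
\L ojasiewicz inequality. The $L^1$ bound for general closed flows is stated as
an expectation in the introduction of \cite{GL}, where further work on the
general case is announced. To our knowledge, Theorems \ref{main1} and
\ref{main2} were open for $n\ge5$.

The estimate has a scale-invariant local form, in which $\mu$ denotes Perelman's
entropy \cite{P}.

\begin{thm}\label{main3}
Let $(\m^n,g(t))$ be a closed Ricci flow on an interval containing
$[t_0-2r^2,t_0]$, and suppose that $\mu(g(t_0-2r^2),\sigma)\ge-Y$ for all
$\sigma\in(0,2r^2]$. Then for every $x_0\in\m$
\[
\int_{B_{g(t_0)}(x_0,r)}r_{\Rm}^{-2}\,dvol_{g(t_0)}\le C(n,Y)\,r^{n-2}.
\]
\end{thm}

We next consider what remains of the other two theorems of \cite{EMT}. By a
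\textbf{shrinking cylinder} we mean the flow $2|t|g_\Gamma+g_{\R^{n-2}}$, $t<0$,
on $\Gamma\times\R^{n-2}$, where $\Gamma$ is $S^2$ or $\mathbb{RP}^2$ with
curvature one. Theorem \ref{strong} below shows that, for most of the measure
$r_{\Rm}^{-2}dvol$, the flow resembles such a cylinder at all but a bounded
number of the relevant scales. It has the following consequence.

\begin{thm}\label{main4}
For every closed Ricci flow on $[0,T)$, either
$\Vol_{g(t)}(\Sigma)=o(T-t)$, or there are $y_j\in\m$ and $\lambda_j\to\infty$
such that $(\m,\lambda_jg(T+t/\lambda_j),y_j)$ converges smoothly to a shrinking
cylinder.
\end{thm}

Buzano--Di Matteo \cite{BDM} proved that in a general flow the scalar curvature
blows up at the Type I rate at the singular points that are locally of Type I.
This cannot hold at all singular points, since a recent preprint \cite{OAI}
constructs high-dimensional singularities with bounded scalar curvature.
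However, a form of it holds almost everywhere, with a sharp constant.

\begin{cor}\label{main5}
For every closed Ricci flow on $[0,T)$ and almost every $p\in\Sigma$,
\[
\limsup_{t\nearrow T}\Big(\int_0^tR(p,s)\,ds-\log\frac1{T-t}\Big)>-\infty,
\quad\text{and hence}\quad\limsup_{t\nearrow T}\,(T-t)R(p,t)\ge1.
\]
\end{cor}

(The second inequality could also be deduced from the estimate of \cite{FL1}.)
We treat only closed manifolds, whereas \cite{EMT} also allows complete
noncompact Type I flows.

Our proof uses neither a neck decomposition nor a \L ojasiewicz inequality. We
normalize the curvature measure to have mass one, evolve it by the conjugate
heat equation, and follow its Boltzmann entropy. The derivative of this entropy
in backward time $\tau$ is Perelman's $\mathcal F$-functional. We show that, up
to integrable errors, each unit of mass contributes at least $1/\tau$ to
$\mathcal F$ once $\sqrt\tau$ exceeds its regularity scale. As the entropy is
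bounded above, this bounds the normalizing constant.

The paper is organized as follows. In Section \ref{selfsim} we recall the
results we need from \cite{P,B1,B2,FL1} and prove a splitting statement. The
entropy is introduced in Section \ref{entropy}. Section \ref{necks} treats
necks, where the contribution $1/\tau$ is exact to first order. There we use an
idea from the sharp splitting theorems of Cheeger--Jiang--Naber \cite{CJN},
Gianniotis \cite{G3} and Fang--Li \cite{FL2}: the squared failure to split is
controlled by the entropy drop at independent points. Section \ref{away} shows
that away from necks the contribution is strictly larger. The theorems are
proved in Section \ref{sing}.

\section{Almost self-similar points}\label{selfsim}

In Sections \ref{selfsim}--\ref{away} we work under the hypotheses of Theorem
\ref{main3}, normalized so that $t_0=0$ and $r=1$. We write $k=n-2$,
$\tau=-t\in(0,1]$ and $\square=\partial_t-\Delta$. Unless stated otherwise, all
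quantities are taken at time $-\tau$, and we omit $dvol$. The maximum principle
gives $R\ge-n/2$. Constants $C$ depend only on $n$ and $Y$. For $U\subseteq\m$,
we write $U^\rho$ for its open $\rho\sqrt\tau$-neighbourhood.

Let $K_x=(4\pi\tau)^{-n/2}e^{-f_x}$ be the conjugate heat kernel based at
$(x,0)$, and let $d\nu_x=K_x\,dvol$. Set
\[
E_x=2\tau(\Ric+\nabla^2f_x)-g,\qquad
v_x=\tau(2\Delta f_x-|\nabla f_x|^2+R)+f_x-n.
\]
The pointed entropy is $W_x(\tau)=\int v_x\,d\nu_x$, and the pointed Nash
entropy is $N_x(\tau)=\int f_x\,d\nu_x-\frac n2=\frac1\tau\int_0^\tau W_x$.

\begin{lemma}[Perelman \cite{P}, Sections 3 and 9]\label{perelman}
We have $v_x\le0$, $-Y\le W_x\le0$ and
\begin{equation}\label{veq}
\partial_\tau v_x=\Delta v_x-2\langle\nabla f_x,\nabla v_x\rangle-\frac{|E_x|^2}{2\tau},
\qquad \tau W_x'=-\frac12\int|E_x|^2d\nu_x.
\end{equation}
\end{lemma}

In the same way, the Nash entropies based at all points of $\m\times(-2,0]$ are
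at least $-Y$ at all scales up to the time $-2$.

\begin{lemma}[Bamler \cite{B1}, Sections 2, 3 and Theorems 7.2, 8.1, 10.2, 11.1]
\label{bamler}\leavevmode
\begin{compactenum}[(i)]
\item There is $\ep_0(n)>0$ such that $N_x(\tau)\ge-\ep_0$ implies
$r_{\Rm}(x,0)\ge\ep_0\sqrt\tau$.
\item For each $x$ and $\tau$ there is a point $c_x$ with
$\int d^2(c_x,\cdot)\,d\nu_x\le C\tau$ and
$K_x\le C\tau^{-n/2}\exp(-d^2(c_x,\cdot)/9\tau)$. In particular $f_x\ge-C$.
\item The Wasserstein distance satisfies
$d_{W_1}(\nu_x,\nu_{x'})\le d_{g(0)}(x,x')$.
\item For Lipschitz $\varphi$ with mean $\bar\varphi=\int\varphi\,d\nu_x$, we have
$\int|\varphi-\bar\varphi|\,d\nu_x\le\sqrt{\pi\tau}\int|\nabla\varphi|\,d\nu_x$.
\item At time $-1$, balls of radius $s\ge1$ have volume at most $Ce^{Cs^2}$.
\end{compactenum}
\end{lemma}

\begin{defn}\label{active}
Let $\varrho(x)^2=\sup\{\tau\in(0,1]:N_x(\tau)\ge-\ep_0\}$. We call $x$
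\textbf{active} at $\tau$ if $\tau>\varrho(x)^2$. Since $N_x$ is nonincreasing,
this means that $N_x(\tau)<-\ep_0$. The \textbf{defect} of $x$ at $\tau$ is
\[
\delta_x(\tau)=\tau-2\tau W_x'(\tau)
-2\int_0^1\min\Big\{\frac s\tau,\frac\tau s\Big\}W_x'(s)\,ds.
\]
\end{defn}

By Lemmas \ref{perelman} and \ref{bamler},
\begin{equation}\label{defect}
r_{\Rm}(x,0)\ge\ep_0\varrho(x),\qquad
\tau+\int|E_x|^2d\nu_x\le\delta_x(\tau),\qquad
\int_0^1\delta_x\dt\le1+6Y.
\end{equation}

The next estimate controls the tails of $\nu_x$ relative to its local mass.

\begin{lemma}\label{tail}
We have $\int\tau|\nabla f_x|^2d\nu_x\le C$. For $U\subseteq\m$ measurable,
$\rho\in(0,1]$ and $\Lambda\ge1$,
\[
\int_{U\cap\{f_x>\Lambda\}}(1+\tau|\nabla f_x|^2)\,d\nu_x
\le C\rho^{-4}\Lambda^{-1}\,\nu_x(U^\rho).
\]
\end{lemma}
\begin{proof}
Drop the index $x$ and put $\hat f=f+C\ge4$. For Lipschitz $\eta$, integrating
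$\eta^2v\le0$ by parts gives
\[
\int\eta^2(\tau|\nabla f|^2+\tau R+f-n)\,d\nu
\le4\tau\int\eta\langle\nabla\eta,\nabla f\rangle\,d\nu.
\]
By Young's inequality,
\begin{equation}\label{agmon}
\int\eta^2(\tau|\nabla f|^2+\hat f)\,d\nu\le\int(16\tau|\nabla\eta|^2+C\eta^2)\,d\nu.
\end{equation}
The choice $\eta=1$ proves the first claim. Now replace $\eta$ by
$\eta\hat f^{1/2}$. As $\hat f\ge4$, the resulting term
$8\eta^2\tau|\nabla f|^2/\hat f$ can be absorbed on the left, so
\[
\int\eta^2\hat f\,(1+\tau|\nabla f|^2)\,d\nu
\le C\int\hat f\,(\tau|\nabla\eta|^2+\eta^2)\,d\nu.
\]
Use this with a cutoff between $U$ and $U^{\rho/2}$, and then use (\ref{agmon})
with a cutoff between $U^{\rho/2}$ and $U^\rho$.
\end{proof}

We need Bamler's structure theory \cite{B2} in the form given by Fang--Li, in
which different base points share one limit space.

\begin{prop}[Fang--Li \cite{FL1}, Theorems 1.3, 1.5, 1.7, 1.9 and Sections 5, 7;
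Bamler \cite{B2}, Theorems 2.10, 2.18]\label{limit}
Let $(\m_i,g_i(t))$, $t\in[-T_i,0]$, $T_i\to\infty$, be closed $n$-dimensional
Ricci flows with all Nash entropies at least $-Y$, and let $x_i\in\m_i$. A
subsequence, based at $(x_i,0)$, converges to a space $Z$ whose regular part
$\cR$ is a Ricci flow spacetime. Moreover:
\begin{compactenum}[(i)]
\item Let $t\in\{-1,0\}$ and $y_i\in\m_i$. If the conjugate heat kernel measures
of $(y_i,t)$ and $(x_i,0)$ have bounded $W_1$-distance at time $-1$, then
$(y_i,t)$ subconverges in $Z$. The limit lies in $\cR$ if $r_{\Rm}(y_i,t)$ is
bounded below.
\item The flows converge smoothly on $\cR$. If $(x_i',0)\to q\in Z$, then
$K_{x_i'}$ converges smoothly on $\cR_{<0}$ to a kernel
$(4\pi\tau)^{-n/2}e^{-f_q}$ with unit mass on each slice $\cR_{-\tau}$, and
$N_{x_i'}(\tau)\to N_q(\tau)$.
\item If $N_q$ is constant, then $\Ric+\nabla^2f_q=g/2\tau$ on $\cR_{<0}$, and the
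vector field $\tau(\partial_t-\nabla f_q)$ is complete there. The slice
$\cR_{-1}$ is connected and lies isometrically in the complete (extended) metric
space $Z_{-1}$, and $Z_{-1}\setminus\cR_{-1}$ has Minkowski dimension at most
$n-4$.
\end{compactenum}
\end{prop}

Suppose that $\delta_{x_i}(\tau_i)\to0$ along a sequence of flows as above, and
rescale so that $\tau_i$ becomes $1$. The time intervals then exhaust
$(-\infty,0]$, and the oscillation of $W_{x_i}$ tends to zero on compact subsets
of $(0,\infty)$. Since $W_{x_i}$ is uniformly bounded, the same is true of
$N_{x_i}$. Thus part (iii) applies to the limit of $(x_i,0)$.

We call $y$ \textbf{$\rho$-regular} at $\tau$ if
$r_{\Rm}(y,-\tau)\ge\rho\sqrt\tau$.

\begin{lemma}\label{core}
There are $\rho_0\in(0,\frac12)$, $\Lambda_0$ and $\delta_0>0$, depending only on
$n$ and $Y$, such that if $\delta_x(\tau)\le\delta_0$, then
\[
\Omega_x:=\{y: y\text{ is $\rho_0$-regular and }f_x(y)\le\Lambda_0\}
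\quad\text{satisfies}\quad\nu_x(\Omega_x)\ge0.99.
\]
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $\rho_0=\delta_0=1/i$ and $\Lambda_0=i$, and
pass to a rescaled limit. Some compact subset of $\cR_{-1}$ has mass greater
than $0.99$. Smooth convergence near this set gives a contradiction.
\end{proof}

\begin{defn}
We call $(y,\tau)$, $\tau<\ep$, the \textbf{centre of an $\ep$-neck} if there are
$\Gamma\in\{S^2,\mathbb{RP}^2\}$ and an embedding
$\Psi:\Gamma\times\overline{B^k}(0,1/\ep)\to\m$, with $y\in\Psi(\Gamma\times\{0\})$,
such that $\tau^{-1}\Psi^*g(-s\tau)$ differs from $2sg_\Gamma+g_{\R^k}$ by less
than $\ep$ in $C^{[1/\ep]}$ for all $s\in[\ep,1/\ep]$.
\end{defn}

The following is a case of the cone-splitting principle; compare
\cite[Section 10]{B2} and \cite[Section 8 and Appendix D]{FL1}.

\begin{prop}\label{split}
Given $\rho,\Lambda,\theta,\ep'>0$, there is $\delta>0$, depending also on $n$
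and $Y$, with the following property. Let $y$ be $\rho$-regular at $\tau$, and
let $x_0,\dots,x_k$ satisfy $\delta_{x_j}(\tau)\le\delta$, $f_{x_j}(y)\le\Lambda$ and
\[
\Big|\bigwedge_{j=1}^k\sqrt\tau\,\nabla(f_{x_j}-f_{x_0})(y)\Big|\ge\theta.
\]
If $x_0$ is active, or if $\tau R(y)\ge\frac12$, then $(y,\tau)$ is the centre of
an $\ep'$-neck.
\end{prop}
\begin{proof}
Take counterexamples with $\delta\to0$, rescaled so that $\tau=1$. By Lemma
\ref{bamler}(ii), each $\nu_{x_j}$ has bounded $W_1$-distance from the point mass
at $y$. So we may pass to a limit in which $(y,-1)$ converges to a point of
$\cR_{-1}$ and the $(x_j,0)$ converge to points of constant Nash entropy, with
potentials $f_j$. The fields $\nabla(f_j-f_0)$, $1\le j\le k$, are parallel and
linearly independent on $\cR_{-1}$.

These fields are complete. Indeed, the flow $\psi_j^s$ of
$\tau(\partial_t-\nabla f_j)$ multiplies both $\tau$ and the metric by $e^{-s}$.
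Hence $\psi_0^{-s}\circ\psi_j^s$ is a smooth path of isometries of $\cR_{-1}$,
with velocity $-\nabla(f_j-f_0)$ at $s=0$. The isometry group of a connected
Riemannian manifold is a Lie group, and its Lie algebra consists of the complete
Killing fields \cite[Chapter VI, Theorem 3.4]{KN}.

It follows that $\cR_{-1}=\Gamma\times\R^k$ for a connected surface $\Gamma$. If
$\Gamma$ were incomplete, $Z_{-1}\setminus\cR_{-1}$ would contain a copy of $\R^k$,
which is impossible because $k>n-4$. So $\Gamma$ is a complete two-dimensional
shrinking soliton, and hence is $\R^2$, the round $S^2$ or the round
$\mathbb{RP}^2$ (see \cite{BM}). In the first case the limit is the Gaussian
soliton, whose curvature and Nash entropy vanish. This is excluded by either
hypothesis. In the other cases self-similarity shows that $\cR_{<0}$ is a
shrinking cylinder, and smooth convergence gives a contradiction.
\end{proof}

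\section{Entropy of a conjugate heat flow}\label{entropy}

Fix a probability measure $dm=w_0\,dvol_{g(0)}$ with bounded density. Let
\[
w=e^{-h}=\int K_x\,dm(x)
\]
be the conjugate heat flow starting from $w_0$, and write $w(U)=\int_Uw$. We set
\begin{gather*}
H(\tau)=-\int w\log w,\qquad \xi=\sqrt\tau\,\nabla h,\qquad
\cI(\tau)=\int|\xi|^2w,\qquad\bar\delta(\tau)=\int\delta_x(\tau)\,dm(x),\\
S=2\tau(\Ric+\nabla^2h),\qquad\Phi=\tfrac9{20}|S|^2+\tfrac1{10}\tau R.
\end{gather*}
Thus $\cI$ is the scale-invariant Fisher information of $w$. (A different use of
Fisher information in Ricci flow can be found in \cite{CK}.)

\begin{lemma}\label{Hlemma}
$\displaystyle H(1)-H(0)\ge\int_0^1\Big(\int\Phi w+\frac{\cI}{10}\Big)\dt-n$.
\end{lemma}
\begin{proof}
We have $H'=F:=\int(R+|\nabla h|^2)w$, and Perelman's formula
\cite[Section 1]{P} reads $F'=-\frac1{2\tau^2}\int|S|^2w$. In particular
$F'\le-\frac2nF^2$, which gives $\tau F\le\frac n2$. Also $F\ge-\frac n2$. Since
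$\frac12\int|S|^2w=\tau F-\tau(\tau F)'$, we find
\[
\int\Phi w+\frac{\cI}{10}=\tau F-\frac9{10}\tau(\tau F)'.
\]
Integrate against $d\tau/\tau$. As $\tau\to0$, the function $w$ stays bounded and
converges to $w_0$ in $L^1$, so $H(\tau)\to H(0)$.
\end{proof}

As $\Phi\ge-C\tau$, the lemma shows in particular that
$\int_0^1\cI\,d\tau/\tau$ is finite.

For $y\in\m$, let $\mathbb E_y$ denote the average over $x$ with respect to the
probability measure $K_x(y)\,dm(x)/w(y)$.

\begin{lemma}\label{three}
Let $X\in T_y\m$, and let $Q$ be an orthogonal projection of $T_y\m$ of rank
three. Then at $y$
\[
|S|^2\ge3-\mathbb E_y\big[\,2\sqrt3\,|E_x|+4\tau|Q(\nabla f_x-X)|^2\big].
\]
\end{lemma}
\begin{proof}
Differentiating $w$ twice gives the standard identities
$\nabla h=\mathbb E_y[\nabla f_x]$ and
$\nabla^2h=\mathbb E_y[\nabla^2f_x]-\mathrm{Cov}$, where $\mathrm{Cov}$ is the
covariance of $\nabla f_x(y)$. Hence $S=g+\mathbb E_y[E_x]-2\tau\,\mathrm{Cov}$.
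Now use $|S|^2\ge2\langle Q,S\rangle-3$ and
$\langle Q,\mathrm{Cov}\rangle\le\mathbb E_y|Q(\nabla f_x-X)|^2$.
\end{proof}

We will estimate $\int\Phi w$ separately on and off the necks. Fix a small
$\ep>0$ and a number $L\ge10$. From now on, constants $C'$ may depend on $\ep$
and $L$ as well as on $n$ and $Y$, while constants $C$ still depend only on $n$
and $Y$. No constant depends on $m$.

Let $\cN\subset\m\times(0,1]$ be the open set of centres of $\ep$-necks. Let
$\hat d$ be the distance to its complement in the metric
$\tau^{-1}g(-\tau)+\tau^{-2}d\tau^2$, and set
\[
\chi=\min\{\hat d/L,1\},\qquad\cT=\{0<\hat d<2L\}\subseteq\cN.
\]
We use the same letters for the time slices of these sets. The Lipschitz
function $\chi$ vanishes for $\tau\ge\ep$. It also vanishes for small $\tau$,
because the flow is smooth at time $0$. Almost everywhere,
\begin{equation}\label{cutoff}
\sqrt\tau\,|\nabla\chi|\le L^{-1}\mathbf 1_\cT,\qquad
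\tau|\partial_\tau\chi|\le L^{-1}\mathbf 1_\cT.
\end{equation}
A shrinking cylinder is invariant under translations and parabolic rescalings.
Hence there is $\ep'=\ep'(n,\ep,L)>0$ such that
\begin{equation}\label{deep}
\hat d\ge2L\quad\text{at the centre of every $\ep'$-neck.}
\end{equation}

\section{Estimates on necks}\label{necks}

We measure the deviation from a cylinder by
\[
a=|A^2-A|+\sqrt\tau\,|\nabla A|,\qquad\text{where }A=2\tau\Ric.
\]
On a shrinking cylinder $A$ is a parallel projection of rank two, so
$a\le C\ep$ on the unit-scale part of an $\ep$-neck. Given $(y,\tau)\in\cN$ with
embedding $\Psi$, write $\mathcal C(z,s)=\Psi(\Gamma\times B^k(z,s))$.

The next lemma says that where $w$ has little Fisher information, its mass must
come from many independent points $x$, and their defects then control $a^2$.

\begin{lemma}\label{local}
There are $D$, $C_1$ and $\ep_1>0$, depending only on $n$ and $Y$, such that the
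following holds for $\ep\le\ep_1$. Let $(y,\tau)\in\cN$, $B=\mathcal C(0,2)$,
$B^+=\mathcal C(0,4D)$ and $\delta>0$, and suppose that
\begin{equation}\label{hyp}
w(B)>C_1\int_{B^+}|\xi|^2w+\frac{C_1}\delta\int\delta_x\,\nu_x(B^+)\,dm(x).
\end{equation}
Then $\sup_Ba^2\le C_1\delta$. If in addition $\delta\le\delta_1(n,Y,\ep,L)$, then
$(y,\tau)\notin\cT$.
\end{lemma}
\begin{proof}
Rescale so that $\tau=1$, and let $s$ denote the rescaled backward time. We
will choose $\Lambda$ first, then $D$, and then $\ep_1$ and $C_1$. The first
conclusion is trivial when $\delta$ is bounded below, so we may assume that
$\delta$ is small in terms of $n$, $Y$ and $D$.

\emph{Step 1: independent points.} Let $z_0=0$, and let $z_1,\dots,z_k$ be $D$
times the standard basis of $\R^k$. We claim that for each $j$ there are
$x_j\in\m$ and $y_j\in\mathcal C(z_j,1)$ with
\begin{equation}\label{occupied}
\delta_{x_j}\le\delta,\qquad f_{x_j}(y_j)\le\Lambda.
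\end{equation}
Suppose this fails for some $j$. We split $w$ according to whether
$\delta_x>\delta$ and apply Lemma \ref{tail} to the remaining points $x$. This gives
\[
w(\mathcal C(z_j,1))\le\frac1\delta\int\delta_x\,\nu_x(B^+)\,dm
+\frac C\Lambda\,w(\mathcal C(z_j,2)).
\]
The Poincar\'e inequality for $\sqrt w$ gives
\[
w(\mathcal C(z_j,2))\le Cw(\mathcal C(z_j,1))+C\int_{B^+}|\xi|^2w.
\]
In both inequalities $C$ is independent of $D$. So we can fix
$\Lambda=\Lambda(n,Y)$ and absorb the term $w(\mathcal C(z_j,1))$. The
Poincar\'e inequality on $B^+$ then bounds $w(B)$ in contradiction to
(\ref{hyp}), provided $C_1$ is large in terms of $D$.

\emph{Step 2: a linear estimate.} Write $f_j$, $K_j$, $E_j$, $v_j$ for the
quantities based at $x_j$. We have $K_j\le C$ for $s\in[\frac12,2]$, so interior
estimates bound the derivatives of $K_j$ on the neck. By (\ref{occupied}),
\begin{equation}\label{gradf}
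|\nabla f_j|(y_j)\le C_2,
\end{equation}
with $C_2$ independent of $D$, and $K_j(y_j,1-2c)\ge c$ for some $c(n,Y)>0$. We
now fix $D=100n(C_2+1)$.

By the parabolic Harnack inequality, $K_j$ is bounded below on
$\mathcal C(0,5D)\times[1-c,2]$. Hence $f_j$ and $E_j$ have bounded derivatives
of every order in the interior of this region. Also $\|E_j\|_{L^2}\le C\delta^{1/2}$
there, by the definition of $\delta_{x_j}$. We claim that at $s=1$
\begin{equation}\label{linear}
\|E_j\|_{C^{10}(B^+)}\le C\delta^{1/2}.
\end{equation}
We use the identities
\begin{equation}\label{Eeq}
\nabla v_j=\dv E_j-E_j(\nabla f_j),\qquad(\partial_t-\Delta_L)E_j=-2\nabla^2v_j,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian. The first follows from the
contracted Bianchi identity. The second follows from
$\partial_t\Ric=\Delta_L\Ric$, $(\partial_t-\Delta_L)\nabla^2=\nabla^2\square$ and
$\square(\tau f_j)=-v_j-\frac n2$.

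In the following estimates we shrink the region slightly at each step. By
interpolation, $\|E_j\|_{C^\ell}\le C_\ell\delta^{1/3}$ for every $\ell$, so
$\||E_j|^2\|_{C^\ell}\le C_\ell\delta^{1/2}$. Differentiating (\ref{veq}) shows
that $dv_j$ solves a linear parabolic system in $s$, with smooth bounded
coefficients and source $-d|E_j|^2/2s$. By (\ref{Eeq}), the norm of $dv_j$ in
$L^2_sH^{-1}$ is at most $C\delta^{1/2}$. Interior estimates therefore give
$\|dv_j\|_{C^\ell}\le C_\ell\delta^{1/2}$. Interior estimates for the second
equation in (\ref{Eeq}), which is parabolic in $t$, now give (\ref{linear}).

\emph{Step 3: splitting.} The Hessian $\nabla^2f_j=\frac12g-\Ric+\frac12E_j$ is
close to $\frac12g_{\R^k}$. A function on $\Gamma\times B^k(0,4D)$ with exactly
this Hessian has the form $\frac14|z-\zeta|^2+\mathrm{const}$. By compactness,
for small $\ep$ and $\delta$ the function $f_j$ is as close as we wish in
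$C^8(\mathcal C(0,3D))$ to such a function, with $\zeta=\zeta_j$. By
(\ref{gradf}), $|\zeta_j-z_j|\le2C_2+2$. The choice of $D$ now shows that
\[
u=(f_1-f_0,\dots,f_k-f_0)
\]
is close to an affine function of $z$ with uniformly invertible linear part.
Thus Proposition \ref{split} applies at $y$, with $\rho$, $\Lambda$, $\theta$
depending only on $n$ and $Y$. Together with (\ref{deep}), it proves the second
conclusion of the lemma.

Write $\cO$ for any quantity bounded by $C\delta^{1/2}$. Let $Q$ be the
orthogonal projection onto $\ker du$. Since $\nabla^2u_j=\frac12(E_j-E_0)$, we
have $\nabla Q=\cO$. Commuting derivatives gives
$\Rm(\cdot,\cdot,\cdot,\nabla u_j)=\cO$ in $C^1$. As $Q$ has rank two, it follows that
\begin{equation}\label{AQ}
A=RQ+\cO\quad\text{in }C^1.
\end{equation}
It remains to show that $R=1+\cO$ and $\nabla R=\cO$ on $B$.

\emph{Step 4: the cross-section is round.} We give a quantitative form of the
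classical Kazdan--Warner argument for two-dimensional solitons. Let $\Gamma'$ be
the level set of $u$ in $\mathcal C(0,3)$ through a given point of $B$. It is a
closed surface close to some $\Gamma\times\{z\}$. Its second fundamental form is
$\cO$, so its Gauss curvature is $\kappa=\frac12R+\cO$. Passing to a double cover
if necessary, we assume that it is a sphere.

Let $X=Q\nabla f_0$. From (\ref{linear}), (\ref{AQ}) and the identity
$\dv E_0-\nabla\tr E_0=2\Ric(\nabla f_0)-\nabla R$, we obtain along $\Gamma'$
\begin{equation}\label{surface}
\nabla^{\Gamma'}X=\tfrac12(1-R)\,g_{\Gamma'}+\cO,\qquad\nabla R=RX+\cO.
\end{equation}
The metric of $\Gamma'$ is $C^4$-close to a round metric, so it is conformal to
one with a factor bounded in $C^1$. The conformal Killing operator is elliptic
and conformally invariant, and by (\ref{surface}) it sends $X$ to $\cO$. Hence
$X=X_0+\cO$ for a conformal Killing field $X_0$.

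The Kazdan--Warner identity \cite{KW,BE} states that
$\int_{\Gamma'}\kappa\dv X_0=0$. Therefore
\[
\int_{\Gamma'}R|X_0|^2=\int_{\Gamma'}\langle X_0,\nabla R\rangle+\cO\|X_0\|_{C^1}
=-\int_{\Gamma'}R\dv X_0+\cO\|X_0\|_{C^1}=\cO\|X_0\|_{C^1}.
\]
Here $R$ is close to $1$, and the $L^2$ and $C^1$ norms are uniformly equivalent
on the six-dimensional space of conformal Killing fields. So $X_0=\cO$, whence
$X=\cO$ and $\nabla R=\cO$ along $\Gamma'$. Integrating the trace of the first
equation in (\ref{surface}) gives $\int_{\Gamma'}(1-R)=\cO$, and thus $R=1+\cO$.
By (\ref{AQ}), $A-Q=\cO$ and $\nabla A=\cO$. This proves $a=\cO$ on $B$.
\end{proof}

From now on we assume $\ep\le\ep_1$.

\begin{cor}\label{sum}
At every time,
\[
\int_\cN a^2w\le C\ep^2\cI+C\bar\delta,\qquad w(\cT)\le C\cI+C'\bar\delta.
\]
\end{cor}
\begin{proof}
Choose a maximal $\sqrt\tau$-separated subset of the slice $\cN$. The
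corresponding sets $B$ cover $\cN$. By volume comparison in the necks, the sets
$B^+$ have bounded overlap. If $\alpha=\sup_Ba^2>0$, then (\ref{hyp}) must fail
for $\delta=\alpha/2C_1$, and so
\[
\alpha\,w(B)\le C_1\alpha\int_{B^+}|\xi|^2w+2C_1^2\int\delta_x\,\nu_x(B^+)\,dm.
\]
Summing and using $\alpha\le C\ep^2$ proves the first estimate. For the second,
choose the centres in $\cT$. Then (\ref{hyp}) fails for $\delta=\delta_1$, and we
sum in the same way.
\end{proof}

On a cylinder with $h$ constant we have $\Phi=1$. We now show that the
first-order deviations from this value integrate to zero.

\begin{prop}\label{onnecks}
\[
\int_0^1\!\!\int\chi\,\Phi w\dt\ge
\int_0^1\Big(\int\chi w-C(\ep+L^{-1})\cI-C'\bar\delta\Big)\dt.
\]
\end{prop}
\begin{proof}
All errors will be bounded by multiples of
\[
\mathcal E=\int_\cN(a^2+a|\xi|+a|\xi|^2)\,w+\frac1L\int_\cT(1+|\xi|)\,w.
\]
We have $a|\xi|\le\ep^{-1}a^2+\ep|\xi|^2$, and $a\le C\ep$ on $\cN$. So Corollary
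\ref{sum} gives
\begin{equation}\label{errors}
\mathcal E\le C(\ep+L^{-1})\cI+C'\bar\delta.
\end{equation}
Put $p_i=\tr A^i$. Since $S=A+2\tau\nabla^2h$,
\begin{equation}\label{Philow}
\Phi\ge1+\tfrac9{20}(p_2-2)+\tfrac1{20}(p_1-2)+\tfrac95\tau\langle A,\nabla^2h\rangle.
\end{equation}
On $\cN$ we have $A\ge-Ca\,g$, so integration by parts and (\ref{cutoff}) give
\begin{equation}\label{hessterm}
\tau\int\chi\langle A,\nabla^2h\rangle w
=\tau\int\big(\chi A(\nabla h,\nabla h)-\chi\langle\dv A,\nabla h\rangle
-A(\nabla\chi,\nabla h)\big)w\ge-C\mathcal E.
\end{equation}

For the remaining terms, recall that $\square R=2|\Ric|^2$ and
$\square|\Ric|^2=-2|\nabla\Ric|^2+4R_{ikjl}R_{ij}R_{kl}$. Commuting derivatives gives
\[
\tr\Ric^3-R_{ikjl}R_{ij}R_{kl}=R_{ik}(\nabla_j\nabla_iR_{jk}-\nabla_i\nabla_jR_{jk}).
\]
With $V_j=4(A_{jk}\nabla_iA_{ik}-A_{ik}\nabla_iA_{jk})$, these identities become
\[
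\tau\square p_1=p_2-p_1,\qquad
\tau\square p_2=2(p_3-p_2)+\tau\dv V+O(\tau|\nabla A|^2).
\]
On $\cN$, two eigenvalues of $A$ are close to $1$ and the others are close to $0$.
Since $2\lambda^3-3\lambda^2+1=(\lambda-1)^2(2\lambda+1)$ and
$2\lambda^3-3\lambda^2=O(\lambda^2)$, we have $2p_3-3p_2+2=O(a^2)$ there. Hence, on $\cN$,
\begin{equation}\label{exact}
\begin{aligned}
p_2-2&=\tau\square p_2-\tau\dv V+O(a^2),\\
p_1-2&=\tau\square(p_2-p_1)-\tau\dv V+O(a^2).
\end{aligned}
\end{equation}
As $\sqrt\tau|V|\le Ca$ on $\cN$, we have
\[
\Big|\tau\int\chi(\dv V)w\Big|
=\Big|\tau\int\langle V,\chi\nabla h-\nabla\chi\rangle w\Big|\le C\mathcal E.
\]
Finally, let $q$ be $p_2$ or $p_2-p_1$, so that $|q|+\sqrt\tau|\nabla q|\le C$ on
$\cN$. The conjugate heat equation gives, for almost every $t$,
\[
\frac d{dt}\int\chi qw=\int\big(\chi\,\square q+q\,\partial_t\chi
-\langle\nabla\chi,\nabla q+q\nabla h\rangle\big)w.
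\]
Since $\chi$ has compact support in $0<\tau<1$, it follows from (\ref{cutoff}) that
\[
\Big|\int_0^1\!\!\int\chi\,(\tau\square q)\,w\dt\Big|\le C\int_0^1\mathcal E\dt.
\]
Insert (\ref{hessterm}) and (\ref{exact}) into (\ref{Philow}), and use (\ref{errors}).
\end{proof}

\section{Estimates away from necks}\label{away}

Away from necks, an active point with small defect sees at most $n-3$ splitting
directions. Lemma \ref{three} turns the three remaining directions into a
strict gain.

\begin{prop}\label{offnecks}
At every time,
\[
\int(1-\chi)\Phi w\ge\frac65\int_{\{x\text{ active}\}}\Big(\int(1-\chi)\,d\nu_x\Big)dm(x)
-\Big(\frac1{100}+\frac CL\Big)\cI-C'\bar\delta.
\]
\end{prop}
\begin{proof}
Let $\rho_0$, $\Lambda_0$, $\delta_0$ and $\Omega_x$ be as in Lemma \ref{core}. By
Lemma \ref{bamler}(ii) and interior estimates for $K_x$, there is
$\sigma=\sigma(n,Y)\in(0,\rho_0/100)$ such that
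\begin{equation}\label{nearcore}
f_x\le\Lambda_0+1\quad\text{and}\quad\sqrt\tau\,|\nabla f_x|\le C
\qquad\text{on }\Omega_x^\sigma.
\end{equation}
Let $\Lambda\ge\Lambda_0+1$ be a constant to be fixed below. Choose
$\delta\le\delta_0$ so that Proposition \ref{split} holds with $\rho=\rho_0/2$,
this $\Lambda$, $\theta=10^{-k}$ and $\ep'$ from (\ref{deep}). Let $\mathcal A$ be
the set of active $x$ with $\delta_x\le\delta$, and put
\[
G=\{\chi<1\}\cap\bigcup_{x\in\mathcal A}\Omega_x,\qquad U=G^\sigma,\qquad
J=\int_U(1-\chi)w.
\]
Every point of $U$ is $\rho_0/2$-regular and has $\hat d<2L$.

\emph{Step 1: $U$ carries most of the mass.} Let $x\in\mathcal A$ and
$\varphi_x=\int(1-\chi)\,d\nu_x$. The function $1-\chi$ vanishes on
$\Omega_x\setminus U$. By Lemma \ref{core}, Lemma \ref{bamler}(iv) and (\ref{cutoff}),
\[
\int_{\m\setminus U}(1-\chi)\,d\nu_x
\le\varphi_x\,\nu_x(\m\setminus\Omega_x)+\int|1-\chi-\varphi_x|\,d\nu_x
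\le\frac{\varphi_x}{100}+\frac2L\nu_x(\cT).
\]
The active points outside $\mathcal A$ have $m$-measure at most
$\bar\delta/\delta$. Therefore
\begin{equation}\label{Jlow}
J\ge0.99\int_{\{x\text{ active}\}}\varphi_x\,dm-\frac2Lw(\cT)-\frac{\bar\delta}\delta.
\end{equation}

\emph{Step 2: a pointwise bound on $U$.} Let $y\in U$, and choose
$x_0\in\mathcal A$ with $y\in\Omega_{x_0}^\sigma$. Consider the vectors
$\sqrt\tau\,\nabla(f_x-f_{x_0})(y)$ for all $x$ with $\delta_x\le\delta$ and
$f_x(y)\le\Lambda$. They all lie within distance $\frac1{10}$ of a subspace of
dimension at most $n-3$. Otherwise we could choose $k$ of them, each at distance
at least $\frac1{10}$ from the span of its predecessors. Proposition \ref{split}
and (\ref{deep}) would then give $\hat d(y,\tau)\ge2L$.

Apply Lemma \ref{three} with $X=\nabla f_{x_0}(y)$ and with $Q$ a projection
onto three directions orthogonal to this subspace. Using (\ref{nearcore}) and
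$2\sqrt3|E_x|\le0.01+300|E_x|^2$, we obtain at $y$
\[
|S|^2\ge2.95-C\,\mathbb E_y\Big[|E_x|^2+(1+\tau|\nabla f_x|^2)
\big(\mathbf 1_{\{\delta_x>\delta\}}+\mathbf 1_{\{f_x(y)>\Lambda\}}\big)\Big].
\]
Multiply by $(1-\chi)w$ and integrate over $U$. By (\ref{defect}) and Lemma \ref{tail},
\begin{equation}\label{Slow}
\int(1-\chi)|S|^2w\ge2.95\,J-C\Big(1+\frac1\delta\Big)\bar\delta
-\frac C\Lambda\,w(U^\sigma),
\end{equation}
with $C$ independent of $\Lambda$ and $\delta$.

\emph{Step 3: absorbing the tail.} Take a maximal $\sigma\sqrt\tau$-separated
set $\{y_i\}\subseteq G$. The balls $B(y_i,3\sigma\sqrt\tau)$ cover $U^\sigma$, and
the balls $B(y_i,\sigma\sqrt\tau)$ lie in $U$. The points $y_i$ are
$\rho_0$-regular, so these balls have bounded overlap and satisfy a uniform
Poincar\'e inequality. Applying it to $\sqrt w$ gives
$w(U^\sigma)\le C(w(U)+\cI)$. At each point of $U\setminus\cT$ we have $\chi=0$,
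so $w(U)\le J+w(\cT)$. By Corollary \ref{sum},
\[
w(U^\sigma)\le C(J+\cI)+C'\bar\delta.
\]
We can therefore fix $\Lambda=\Lambda(n,Y)$, and with it $\delta$, so that
(\ref{Slow}) becomes
\[
\int(1-\chi)|S|^2w\ge2.9\,J-\frac{\cI}{100}-C'\bar\delta.
\]
Now $\Phi\ge\frac9{20}|S|^2-C\tau$, $\tau\le\bar\delta$ and
$\frac9{20}\cdot2.9\cdot0.99>\frac65$. The proposition follows from (\ref{Jlow})
and Corollary \ref{sum}.
\end{proof}

\section{Singular sets}\label{sing}

In the normalization $t_0=0$, $r=1$, define
\[
b_\ep(x)=\int_{\varrho(x)^2}^1
\nu_x\big(\{y:(y,\tau)\text{ is not the centre of an $\ep$-neck}\}\big)\dt.
\]
This counts the scales above $\varrho(x)$ at which $x$ fails to see a neck. For
general $t_0$ and $r$, we define $\varrho$ and $b_\ep$ by translation and
parabolic rescaling. Thus $\varrho\le r$ is a length and $b_\ep$ is scale-invariant.

\begin{thm}\label{strong}
Under the hypotheses of Theorem \ref{main3}, for every $\ep\in(0,1)$ there is
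$C'=C'(n,Y,\ep)$ such that
\begin{align*}
\int_{B_{g(t_0)}(x_0,r)}\varrho^{-2}e^{b_\ep/5}\,dvol_{g(t_0)}&\le C'r^{n-2},\\
\int_\m\varrho^{-2}e^{b_\ep/5}\,dvol_{g(t_0)}&\le C'r^{-2}\,\Vol_{g(t_0-r^2)}(\m).
\end{align*}
\end{thm}
\begin{proof}
Normalize $t_0=0$ and $r=1$. Decreasing $\ep$ increases $b_\ep$, so we may assume
that $\ep$ is small. Fix $L=L(n,Y)$ large and $\ep$ small enough that the
multiples of $\cI$ in Propositions \ref{onnecks} and \ref{offnecks} add up to at
most $\cI/10$. Insert both propositions into Lemma \ref{Hlemma}, and recall from
(\ref{defect}) that $\int_0^1\bar\delta\,d\tau/\tau\le C$. Since
$\int\chi w\ge\int_{\{x\text{ active}\}}\int\chi\,d\nu_x\,dm$, we obtain
\[
H(1)-H(0)\ge\int_0^1\!\!\int_{\{x\text{ active}\}}
\Big(1+\frac15\int(1-\chi)\,d\nu_x\Big)dm(x)\dt-C'.
\]
As $\chi=0$ outside $\cN$, this gives, for every $m$ with bounded density,
\begin{equation}\label{key}
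H(1)-H(0)\ge\int\phi\,dm-C',\qquad\text{where }\phi=\log\varrho^{-2}+\tfrac15b_\ep.
\end{equation}

The flow is smooth at time $0$, so $\varrho$ is bounded below and $\phi$ is
bounded. Let $\Omega$ be $B_{g(0)}(x_0,1)$ or $\m$, and choose
\[
w_0=\Theta^{-1}e^\phi\mathbf 1_\Omega,\qquad\Theta=\int_\Omega e^\phi\,dvol_{g(0)}.
\]
Then $H(0)=\log\Theta-\int\phi\,dm$, and (\ref{key}) becomes
\[
\log\Theta\le H(1)+C'.
\]
By Jensen's inequality, $H(1)\le\int\psi w+\log\int e^{-\psi}$ for every function
$\psi$ at time $-1$. For $\Omega=\m$ we take $\psi=0$, which proves the second
estimate. For the ball we take $\psi=C_3\,d^2(c_{x_0},\cdot)$. If $C_3(n,Y)$ is
large, then $\int e^{-\psi}\le C$ by Lemma \ref{bamler}(v). By Lemma
\ref{bamler}(ii) and (iii), $d(c_x,c_{x_0})\le C$ for all $x\in\Omega$, and hence
$\int\psi w\le C$. This proves the first estimate.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main3}, \ref{main2} and \ref{main1}]
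Theorem \ref{main3} follows from Theorem \ref{strong}, because $b_\ep\ge0$ and
$r_{\Rm}\ge\ep_0\varrho$.

Now let $g(t)$, $t\in[0,T)$, be a closed Ricci flow. The number
$Y=-\inf_{0<\sigma\le T}\mu(g(0),\sigma)$ is finite. The total volume is bounded,
because $R$ is bounded below. Applying Theorem \ref{strong} with
$t_0=t\in[T/2,T)$ and $r^2=t/2$ gives
\begin{equation}\label{global}
\int_\m\varrho^{-2}e^{b_\ep/5}\,dvol_{g(t)}\le C_\ep,
\end{equation}
with $C_\ep$ independent of $t$. On $[0,T/2]$ the curvature radius is bounded
below. This proves Theorem \ref{main2}, the last claim following from
$\frac d{dt}\Vol_{g(t)}(\m)=-\int R$.

If $r_{\Rm}(p,t)>\sqrt{T-t}$, then $|\Rm|$ is bounded near $p$ up to time $T$. Hence
\begin{equation}\label{onSigma}
r_{\Rm}(\cdot,t)\le\sqrt{T-t}\quad\text{on }\Sigma,
\end{equation}
and so $\Vol_{g(t)}(\Sigma)\le(T-t)\int_\m r_{\Rm}^{-2}\le C(T-t)$. This proves
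Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Suppose that $\Vol_{g(t_i)}(\Sigma)\ge c(T-t_i)$ for some $c>0$ and
$t_i\nearrow T$. Fix $\ep>0$ and $\Lambda\ge\ep_0^{-2}$, and take $t_0=t_i$ and
$r^2=t_i/2$. By (\ref{onSigma}), $\varrho^2\le\ep_0^{-2}(T-t_i)$ on $\Sigma$. By
(\ref{global}), there are then points $x_i\in\Sigma$ with $b_\ep(x_i)\le\beta$,
where $\beta$ is independent of $i$.

For large $i$, the interval $[\Lambda(T-t_i),e^{\beta+1}\Lambda(T-t_i)]$ lies in
$[\varrho(x_i)^2,r^2]$. Its logarithmic length is $\beta+1$. So for some $\tau_i$
in this interval there is a centre $(y_i,\tau_i)$ of an $\ep$-neck, with respect to
the base time $t_i$. We have $\tau_i\to0$ and $T-t_i\le\tau_i/\Lambda$. Letting
$\ep\to0$ and $\Lambda\to\infty$, a diagonal sequence with $\lambda=1/\tau$ has
the required convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main5}]
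We have $dvol_{g(t)}=\exp(-\int_0^tR\,ds)\,dvol_{g(0)}$. By Fatou's lemma and
Theorem \ref{main1},
\[
\int_\Sigma\liminf_{t\nearrow T}\frac{\exp(-\int_0^tR(p,s)\,ds)}{T-t}\,dvol_{g(0)}(p)\le C.
\]
The integrand is therefore finite almost everywhere, which is the first claim.
It cannot be finite at a point where $(T-t)R(p,t)\le\lambda<1$ for all $t$ near
$T$. This proves the second claim.
\end{proof}

\end{document}
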